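\documentclass[11pt,a4paper]{amsart}

\usepackage{amsthm, amsfonts, amssymb, amsmath, enumerate, mathrsfs}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem*{main*}{Theorem}
\newtheorem*{mcorol*}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\OO}{\mathscr{O}}
\newcommand{\sA}{\mathscr{A}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\EExt}{\mathscr{E}xt}
\newcommand{\HHom}{\mathscr{H}om}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\la}{\langle}
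\newcommand{\ra}{\rangle}
\newcommand{\Kn}{\mathrm{K3}^{[n]}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\hh}{h}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\cl}{Cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\cok}{coker}

\begin{document}

\title[Birationality of hyperk\"ahler polarizations]{On the birationality of general polarizations \\ of hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on a general polarized hyperk\"ahler manifold of $\Kn$ or
generalized Kummer type, a primitive polarization of square at least $6$
defines a birational map onto its image, whatever the dimension and the
divisibility.
\end{abstract}

\maketitle

\section{Introduction}

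A hyperk\"ahler manifold is a simply connected compact K\"ahler manifold whose
holomorphic $2$-forms are the multiples of a symplectic one.
Two infinite series are known, namely the deformations of Hilbert schemes of
points on K3 surfaces and those of generalized Kummer varieties.
A few of their polarized families have been described by projective geometry,
among them varieties of lines on cubic fourfolds \cite{BD}, double EPW sextics
\cite{OG06}, Debarre--Voisin fourfolds \cite{DV} and double EPW cubes
\cite{IKKR}. An account of the subject can be found in \cite{Deb}.

Given any polarized family, one would like to know whether the sections of the
polarization $H$ provide a projective model of its general member $X$.
For K3 surfaces this was settled by Mayer and Saint-Donat \cite{May,SD}: they
do as soon as $H^2\ge 4$.
In dimension $2n\ge 4$ the role of $H^2$ is played by the Beauville--Bogomolov
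square $q(H)$, and a second invariant appears, the divisibility of $H$.
Base point freeness was studied by Rie\ss{} and Varesco \cite{Rie,Var}.
Very ampleness for large $q(H)$ was proved by Debarre \cite[Corollary 3.9]{Deb}
for $\Kn$ type and divisibility at most $2$, and recently by Pilastro
\cite{Pil} for both series and higher divisibility.
When the divisibility is at least $2$, their bounds on $q(H)$ grow linearly
with $n$, so for a given square they reach only finitely many dimensions.

Our aim is to show that, for birationality, a single bound works in all
dimensions and divisibilities, and to find the best such bound.

\medskip

Let us be more precise. A \emph{polarized hyperk\"ahler manifold} is a pair
$(X,H)$ where $H$ is an ample line bundle whose class is primitive in
$\HH^2(X,\Z)$. The \emph{divisibility} of $H$ is the positive generator of the
ideal $q(H,\HH^2(X,\Z))$. These pairs have quasi-projective coarse moduli
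spaces, which may have several components even when the deformation type, the
square and the divisibility are fixed. We are concerned with the rational map:
\[
\varphi_H : X \dashrightarrow \p(\HH^0(X,H)^*).
\]

\begin{main*}
Let $n\ge 2$, and let $\sM$ be any irreducible component of the moduli space of
polarized hyperk\"ahler manifolds $(X,H)$ of dimension $2n$, of $\Kn$ type or
of generalized Kummer type, with:
\[
q(H)\ge 6.
\]
Then $\varphi_H$ is birational onto its image for all $(X,H)$ in a dense
Zariski open subset of $\sM$.
\end{main*}

The form $q$ is even, and neither of the two smaller values can be allowed in
this statement. Indeed $\varphi_H$ has degree $2$ for double EPW sextics, where
$q(H)=2$, and for double EPW cubes, where $q(H)=4$.
We make no claim on the base locus of $|H|$.

The theorem applies to the locally complete families, of unbounded dimension
and divisibility, constructed in \cite{BLMNPS,PPZ}.

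\begin{mcorol*}
Let $X$ be a moduli space of stable objects with primitive Mukai vector in the
Kuznetsov component of a very general cubic fourfold, or of a very general
Gushel--Mukai fourfold. If $\dim(X)\ge 10$, then the ample generator of
$\Pic(X)$ defines a birational map onto its image.
\end{mcorol*}

For a dense set of points of $\sM$, we realize $X$ as a moduli space of vector
bundles $E$ on a surface, in such a way that $\varphi_H(E)$ determines the
theta divisor of the restriction of $E$ to a curve of genus $q(H)/2+1$.
This divisor is determinantal, and we recover $E$ from its class group.

Theta divisors were used to study linear systems on hyperk\"ahler manifolds by
O'Grady \cite{OG05}. Brivio--Verra and Hitching--Hoff \cite{BV,HiHo} showed
that a general bundle on a general curve is determined by its theta divisor
when the genus is large with respect to the rank. Here the rank is much larger
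than the genus and the restricted bundles are not general, so those results do
not apply.

\subsection{Structure of the paper}

Section \ref{basic} reduces the problem to moduli of bundles on suitable
surfaces. Section \ref{petri} proves a Petri-type property for the restrictions
of these bundles to curves. In Section \ref{fibres} we use it to describe the
fibres of $\varphi_H$ and to prove the theorem.

\subsection{Notations and conventions}

We work over $\C$. Projective spaces and bundles parametrize lines.
A very general point is one lying outside a countable union of proper closed
subsets. We write $U$ for the hyperbolic plane, and we set
$\Lambda=U^4\oplus E_8(-1)^2$ in the $\Kn$ case and $\Lambda=U^4$ in the Kummer
case. Accordingly, $S$ is a projective K3 or abelian surface.
The Mukai pairing on $\HH^{\rm ev}(S,\Z)\cong\Lambda$ is:
\[
\la (r,\ell,s),(r',\ell',s')\ra=\ell\cdot\ell'-rs'-r's,
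\]
and $x^2=\la x,x\ra$. The \emph{class} of a sheaf is its Mukai vector, and
$e=(0,0,1)$ is the class of a point.
If $G$ is a simple sheaf of class $x$, the trace of the Yoneda product is a
symplectic form on $\Ext^1(G,G)$, a space of dimension $x^2+2$, see
\cite{Mu84}. In particular $x^2\ge-2$.
Stability always means slope stability. The \emph{stable factors} of a
torsion-free sheaf are the quotients, stable and torsion-free, of some
refinement of its Harder--Narasimhan filtration.

\section{Basic constructions} \label{basic}

\subsection{Moduli of sheaves and the Torelli theorem} \label{known}

We first list the known results that we need.
Let $v$ be a primitive algebraic Mukai vector of positive rank on $S$, with
$v^2=2n-2$ if $S$ is a K3 surface and $v^2=2n+2$ if $S$ is abelian.
Let $L$ be an ample class for which all semistable sheaves of class $v$ are
stable. Their moduli space $M$ is a smooth irreducible projective symplectic
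variety of dimension $v^2+2$.
Set $X_v=M$ in the K3 case. In the abelian case let $X_v$ be a fibre of the
Albanese map of $M$; these fibres are permuted transitively by
$S\times\Pic^0(S)$.
Then $X_v$ is a hyperk\"ahler $2n$-fold of $\Kn$ or generalized Kummer type,
and Mukai's map $\theta:v^\perp\to\HH^2(X_v,\Z)$ is a Hodge isometry, see
\cite[Theorems 0.1, 0.2 and 8.1]{Yos}.

Every manifold $X$ of one of the two types has a distinguished
$\mathrm{O}(\Lambda)$-orbit of primitive embeddings $\HH^2(X,\Z)\to\Lambda$,
which we call \emph{canonical}. This orbit is preserved by parallel transport,
and for $X_v$ it contains $\theta^{-1}$. For this and for (T1) below, see
\cite[\S 9]{Ma11} in the $\Kn$ case, and \cite[\S 4]{Wie}, \cite{Ma23,Mon,Yos}
in the Kummer case.

\begin{enumerate}[(T1)]
\item Let $\iota$, $\iota'$ be canonical embeddings for $X$, $X'$ with the same
image. In the $\Kn$ case, one of $\pm\iota'^{-1}\iota$ is a parallel transport
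operator. In the Kummer case, one of $\pm\iota'^{-1}\iota$,
$\pm\iota'^{-1}\varsigma\iota$ is, where $\varsigma$ is the reflection in any
given vector of square $-2$ of the image.
\item A parallel transport operator which is a Hodge isometry and sends some
K\"ahler class to a K\"ahler class is induced by an isomorphism
\cite[Theorem 1.3]{Ma11}.
\item The period map embeds $\sM$ as a Zariski open subset of an arithmetic
quotient $\Omega/\Gamma$ of its period domain \cite[Theorem 1.10]{Ma11}.
\end{enumerate}

\subsection{Surfaces adapted to a polarization}

Fix a component $\sM$ as in the theorem, a point $(X_0,H_0)$ of $\sM$, and a
canonical embedding $\iota_0$ for $X_0$. Its image is $v^\perp$ for a primitive
vector $v\in\Lambda$. We set:
\[
w=\iota_0(H_0),\qquad w^2=2d,\qquad g=d+1\ge 4,\qquad
P=(\Q v+\Q w)\cap\Lambda.
\]
The lattice $P$ is even and positive definite, and $\Omega$ is a component of
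the period domain of $P^\perp$. Let $t$ be the index of $\Z v+\Z w$ in $P$.
Since $\Lambda$ is unimodular, $v^\perp$ surjects onto $\Hom(P/\Z v,\Z)$, so
$t$ is the divisibility of $H_0$.

If $(v^2,w^2,t)=(2,6,2)$, the general point of $\sM$ is the variety of lines of
a cubic fourfold with its Pl\"ucker polarization, which is very ample
\cite{BD,Deb}. So from now on we assume:
\begin{equation} \label{notfano}
(v^2,w^2,t)\ne(2,6,2).
\end{equation}

\begin{dfn} \label{adapted}
Put $m_0=4v^2+w^2+2$. A surface $S$, with an isometry
$\Lambda\cong\HH^{\rm ev}(S,\Z)$, is \emph{adapted} if the following holds.
\begin{enumerate}[a)]
\item The lattice $N=\Z\oplus\NS(S)\oplus\Z$ contains $P$, and
$v=(r,\ell,s)$, $w=(0,L,\chi)$, with $\rho=r/t>t^2m_0$.
\item The sublattice $N_0=P\oplus\Z e$ is primitive in $N$.
\item For $x\in N\setminus N_0$, the component of $x$ orthogonal to $N_0$ has
square less than $-4r^2m_0$.
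\item The class $L$ is ample.
\end{enumerate}
\end{dfn}

Assume a), b) and c). The ranks of the elements of $P$ are the multiples of
$\rho$. Any $x\in N$ can be written as $x=\alpha v+\beta w+\kappa e+\eta$, with
rational coefficients and $\eta\perp N_0$, and then:
\begin{equation} \label{square}
\rk(x)=\alpha r,\qquad x^2=\alpha^2v^2+\beta^2w^2-2\kappa\rk(x)+\eta^2.
\end{equation}
If $\eta=0$, then $\kappa\in\Z$ and $\alpha v+\beta w\in P$.
Take for instance $x=(0,D,0)$ with $D\neq0$ and $D^2\ge-2$, so that
$D\cdot L=\beta w^2$. Either $\eta=0$ and $\beta$ is a non-zero integer, or
$\beta^2w^2\ge-\eta^2-2\ge w^2$. Hence:
\begin{equation} \label{curves}
|D\cdot L|\ge L^2,\qquad\mbox{for all $0\ne D\in\NS(S)$ with $D^2\ge-2$.}
\end{equation}

\subsection{Sheaves on an adapted surface} \label{sheaves}

Let $S$ be adapted; stability is taken with respect to $L$.
By \eqref{curves}, every curve of $S$ has degree at least $L^2=2d\ge6$.
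So line bundles of class $L$ are globally generated, see \cite{SD} and
\cite[\S 10.1]{BL}. The smooth curves of class $L$ have genus $g$, and form an
irreducible variety $\bB$ of dimension $g$.
A general one is not hyperelliptic. This follows from \cite{SD} for K3
surfaces, and for abelian surfaces from the fact that hyperelliptic curves move
only by translation \cite{Pir}.

Let $M'$ be the moduli space of sheaves $F$ of class $w$ which are line bundles
on a curve of $\bB$. It is smooth and irreducible of dimension $2g$, with
tangent space $\Ext^1(F,F)$ at $F$.

For $x\in N$ of positive rank, the slope of $x$ minus the slope of $v$ is
$\la x,w\ra/\rk(x)=2d\beta/\rk(x)$. So slopes are compared by $\beta/\rk(x)$.
The following lemma confines to $P$ the classes that we will meet.

\begin{lem} \label{classes}
Let $G_1,\ldots,G_k$ be stable torsion-free sheaves, of classes
$x_i=\alpha_iv+\beta_iw+\kappa_ie+\eta_i$, with all $\beta_i\le0$ or all
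$\beta_i\ge0$. Assume that:
\[
x_1+\cdots+x_k=\alpha v+\beta w+me,\qquad \alpha\le1,\quad|\beta|\le1,\quad m\ge0.
\]
Then $m=0$ and all the $x_i$ lie in $P$.
\end{lem}

\begin{proof}
Put $r_i=\rk(G_i)$. We have $\alpha_i\le1$, $|\beta_i|\le1$ and $x_i^2\ge-2$,
so \eqref{square} gives $\kappa_i\le(m_0+\eta_i^2)/2r_i$.
Since $k\le r$ and $r_i\le r$, a single non-zero $\eta_i$ would make
$m=\sum\kappa_i$ negative, by c). So all $\eta_i$ vanish.
Then $\kappa_i$ is an integer and $r_i\ge\rho>m_0$, whence $\kappa_i\le0$.
As $m\ge0$, all $\kappa_i$ are zero.
\end{proof}

We put $u=v-w$. We call a class \emph{interior} if it lies in $P$ and has the
form $\alpha v-\beta w$ with $0<\alpha<1$ and $0<\beta<1$.
Since $v$ and $w$ are primitive, every element of $P\setminus(\Z v+\Z w)$ is
congruent to an interior class modulo $\Z v+\Z w$.

\begin{lem} \label{subsheaves}
Let $E$ be a semistable sheaf of class $v$.
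\begin{enumerate}[i)]
\item The sheaf $E$ is stable and locally free.
\item For $F\in M'$, any non-zero map $f:E\to F$ is surjective, so its kernel
$G_f$ has class $u$.
\item The kernel and the image of a non-zero, non-invertible endomorphism of
$G_f$ have interior classes.
\item If $A\subset E$ has interior class, then $E/A$ is torsion-free, and the
stable factors of $A$ and of $E/A$ have classes in $P$.
\end{enumerate}
\end{lem}

\begin{proof}
We apply Lemma \ref{classes} repeatedly. The stable factors of $E$ have classes
in $P\cap\Q v=\Z v$, so there is only one. The stable sheaf $E^{**}$ has class
$v+me$ with $m\geq 0$, so $E=E^{**}$. This gives i).

The stable factors of any subsheaf of $E$ have $\beta_i\le0$.
The cokernel of $f$ has finite length $m$ and its kernel has class $u+me$,
which gives ii). In iii), the kernel and the image are non-zero subsheaves of
$E$ whose classes add up to $u$. So these classes lie in $P$, and they are
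interior because $E$ is stable.

For iv), let $\bar A$ be the saturation of $A$. If $\bar A/A$ had
one-dimensional support, then by \eqref{curves} the coefficient of $w$ in the
class of $\bar A$ would exceed that of $A$ by at least $1$. It would then be
positive, which is impossible. So $\bar A/A$ has finite length, and this length
is zero by Lemma \ref{classes}. The same lemma applies to the stable factors of
$A$, and to those of $E/A$, which have $\beta_i\ge0$.
\end{proof}

By i), the varieties $M$ and $X_v$ of \S\ref{known} are defined.
For $E\in M$ and $F\in M'$ we have $\chi(E,F)=0$ and $\Ext^2(E,F)=0$.
So the locus:
\begin{equation} \label{sections}
\{E\in X_v \mid \Hom(E,F)\ne0\}
\end{equation}
is the zero set of a section, possibly zero, of a determinant line bundle $H_v$
on $X_v$. This line bundle does not depend on $F$, and
$c_1(H_v)=\pm\theta(w)$. It is nef, because a power of it defines the morphism
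to the Donaldson--Uhlenbeck space, see \cite[\S\S 8.1, 8.2]{HL}.

\begin{lem} \label{dense}
Every non-empty Zariski open subset $\sU$ of $\sM$ contains a pair $(X_v,H_v)$
coming from an adapted surface.
\end{lem}

\begin{proof}
By \cite[Theorem 1.14.4]{Nik} we may assume that $P$ lies in the first two
copies of $U$ in $\Lambda$. Let $(e_3,f_3)$ and $(e_4,f_4)$ be standard bases
of the other two. By unimodularity there is $z\in U^2$ with $\la z,w\ra=0$ and
$\la z,v\ra=-t$. For positive integers $\rho$ and $k$, we define:
\[
e=\rho z+e_3-\tfrac12\rho^2z^2f_3,\qquad y=f_3+e_4-kf_4,
\]
and $N_0=P\oplus\Z e$, $N=N_0\oplus\Z y$. Then:
\[
e^2=\la e,w\ra=0,\qquad\la e,v\ra=-\rho t,\qquad\la e,y\ra=1.
\]
The coefficients of $e_3$ and $e_4$ show that $N_0$ and $N$ are primitive.
The lattice $N_0$ has signature $(2,1)$ and discriminant $-\rho^2w^2$.
The component of $y$ orthogonal to $N_0$ has square $-\Delta$, where
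$\Delta-2k$ does not depend on $k$.

The image $D_\rho$ of $\Omega\cap N_0^\perp$ in $\Omega/\Gamma$ is an
irreducible algebraic hypersurface. Its very general point has transcendental
lattice $N_0^\perp$, so the $D_\rho$ are pairwise distinct. By (T3) we can fix
$\rho>t^2m_0$ such that $D_\rho$ meets $\sU$.
In the same way, for large $k$ the images of $\Omega\cap N^\perp$ are pairwise
distinct hypersurfaces of $D_\rho$. We fix $k$ such that this image meets $\sU$
and $\Delta>4\rho^2t^2m_0$.

Let $\sigma$ be a very general point of $\Omega\cap N^\perp$. It is the period
of a pair $(X,H)\in\sU$, for a canonical embedding $\iota$ obtained from
$\iota_0$ by parallel transport, with $\iota(H)=w$.
The vectors $e$, $y$ span a hyperbolic plane; let $\Lambda'$ be its orthogonal
complement. By surjectivity of the period map (see \cite{Shi} for tori) there
is a K3 surface or a torus $S$ with $\HH^2(S,\Z)\cong(\Lambda',\sigma)$.
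We extend this to an isometry $\Lambda\cong\HH^{\rm ev}(S,\Z)$ sending $e$ to
$(0,0,1)$. Conditions a), b), c) hold, and $S$ is projective since $L^2>0$.
By \eqref{curves}, $L$ is orthogonal to no algebraic class of square $-2$. After
changing the isometry on $\HH^2(S,\Z)$ by a sign and by reflections in
$(-2)$-curves, $L$ is ample. So $S$ is adapted.

In the $\Kn$ case, one of the Hodge isometries $\pm\theta\iota$ is a parallel
transport operator by (T1). It preserves positive cones, so it sends the ample
class $H$ to the nef class $H_v$. Hence it sends some K\"ahler class close to
$H$ to a K\"ahler class, and $(X,H)\cong(X_v,H_v)$ by (T2).

In the Kummer case, $N^\perp$ is the orthogonal complement of a primitive
sublattice of signature $(1,1)$ in $\Lambda'\cong U^3$. So it contains a copy of
$U$, again by \cite{Nik}. Let $\varsigma$ be the reflection in a vector of
square $-2$ of $N^\perp$. The point $\varsigma(\sigma)$ is also very general in
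$\Omega\cap N^\perp$, and gives $(X',H')\in\sU$ with an embedding $\iota'$.
As $\iota'^{-1}\iota$ is a parallel transport operator, (T1) shows that one of
the Hodge isometries $\pm\theta\iota$, $\pm\theta\varsigma\iota'$ is a parallel
transport operator too. As before, $(X_v,H_v)$ is isomorphic to $(X,H)$ or to
$(X',H')$.
\end{proof}

\subsection{Theta divisors as degeneracy loci} \label{theta}

Let $C$ be a smooth curve of genus $g$, and let $V$ be a vector bundle on $C$ of
rank $r$ and integral slope. Let $J$ be the component of $\Pic(C)$ formed by
the $\xi$ with $\chi(V\otimes\xi)=0$, and $\vartheta\in\HH^2(J,\Z)$ its
principal polarization.
Choose a Poincar\'e bundle $\sP$ on $C\times J$ which is trivial on some
$\{x_0\}\times J$, and a reduced divisor $D$ of large degree on $C$.
Pushing forward to $J$ the restriction map
$V(D)\otimes\sP\to(V(D)\otimes\sP)|_{D\times J}$, we get a morphism of vector
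bundles of equal rank:
\[
\psi:\sA\to\sB.
\]
Its kernel and cokernel at $\xi$ are $\HH^0(V\otimes\xi)$ and
$\HH^1(V\otimes\xi)$. We define:
\[
\Theta_V=\{\det(\psi)=0\},\qquad\sL_V=\cok(\psi).
\]
The bundle $\sB$ is a sum of algebraically trivial line bundles.
A filtration of $V$ with invertible quotients presents $\sA$ as an iterated
extension of $r$ Picard bundles. Hence $\sA^*$ is ample and
$\ch(\sA)=\rk(\sA)-r\vartheta$, see \cite{FL} and \cite[Chapter VII]{ACGH}.

Let $\pi:\p(\sA)\to J$ be the projection, and let $Y_V\subset\p(\sA)$ be the
zero scheme of the section of the ample bundle $\pi^*\sB(1)$ given by $\psi$.
Its points are the pairs $(\xi,[f])$ with $0\ne f\in\HH^0(V\otimes\xi)$.
The derivative of $\psi$ at $\xi$ induces the cup product
$\HH^1(\OO_C)\otimes\HH^0(V\otimes\xi)\to\HH^1(V\otimes\xi)$, which is dual to
the Petri pairing:
\begin{equation} \label{pairing}
\HH^0(V\otimes\xi)\times\HH^0(\omega_C\otimes V^*\otimes\xi^*)\to\HH^0(\omega_C).
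\end{equation}
So $Y_V$ is smooth of dimension $g-1$ at all its points over $\xi$ if and only
if \eqref{pairing} has no zero divisors.

\begin{dfn}
The bundle $V$ is \emph{regular} if \eqref{pairing} has no zero divisors for all
$\xi$ outside a closed subset of codimension at least $5$ in $J$.
\end{dfn}

\section{Petri pairing of a restricted bundle} \label{petri}

Let $S$ be adapted. For $E\in M$ and $C\in\bB$, put $V=E^*|_C$. The variety $J$
is then the fibre of $M'\to\bB$ over $C$. If $F\in M'$ corresponds to
$\xi\in J$, we have $\Ext^i(E,F)=\HH^i(V\otimes\xi)$.
This section is devoted to the following statement.

\begin{prop} \label{regular}
For very general $E\in M$, the bundle $E^*|_C$ is regular for all $C$ in a dense
open subset of $\bB$.
\end{prop}

As in Lazarsfeld's proof of the Gieseker--Petri theorem \cite{La86}, we relate
the failure of this property to endomorphisms of a kernel bundle. So we
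consider the closed set:
\[
Z=\{(E,F)\in M\times M'\mid\mbox{$G_f$ is not simple for some $0\ne f\in\Hom(E,F)$}\}.
\]
The first two lemmas show that it is enough to bound the dimension of $Z$, and
the other three provide the bound.

\begin{lem} \label{finite}
Let $E\in M$, and let $0\to A_z\to E\to Q_z\to0$ be a flat family of pairwise
distinct quotients, parametrized by a projective space. Assume that all $A_z$
and $Q_z$ are simple, and that their classes $a$ and $v-a$ are not
proportional. Then only finitely many $z$ give the same pair of isomorphism
classes $(A_z,Q_z)$.
\end{lem}

\begin{proof}
Simple sheaves are parametrized by an algebraic space \cite{AK}, so the $z$
with $A_z\cong A$ and $Q_z\cong Q$ form a closed set. Suppose that it contains
an irreducible curve, and let $R$ be its normalization.
On $S\times R$ the family reads:
\[
0\to A\boxtimes\sN_1\to E\boxtimes\OO_R\to Q\boxtimes\sN_2\to0,
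\]
for line bundles $\sN_i$ on $R$. Taking Chern characters we get
$\deg(\sN_1)a+\deg(\sN_2)(v-a)=0$, so $\deg(\sN_2)=0$.
The induced map $R\to\p(\Hom(E,Q))$ is therefore constant, a contradiction.
\end{proof}

\begin{lem} \label{injective}
Assume that $E$ lies on no rational curve of $M$, and that $(E,F)\notin Z$.
Then every non-zero $f:E\to F$ induces a surjection
$\Ext^1(F,F)\to\Ext^1(E,F)$.
\end{lem}

\begin{proof}
The Serre dual map is $\Ext^1(F,E)\to\Ext^1(F,F)$. Its kernel is
$\Ext^1(F,G_f)/\C\delta$, where $\delta$ is the class of
$0\to G_f\to E\to F\to0$. Suppose that this kernel is not zero, and take a line
through $[\delta]$ in $\p(\Ext^1(F,G_f))$.
Since stability is open, the corresponding extensions define a map $\p^1\to M$
through $E$, and this map must be constant.
So a general point $\lambda$ of the line gives a surjection
$f_\lambda:E\to F$ with kernel isomorphic to $G_f$.
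The sheaves $G_f$ and $F$ are simple, so $[f_\lambda]$ determines $\lambda$.
Thus infinitely many points of $\p(\Hom(E,F))$ have isomorphic kernels,
contrary to Lemma \ref{finite}.
\end{proof}

\begin{lem} \label{lattice}
Let $a$ be an interior class, $b=u-a$, and assume $a\ne b$.
Then $\la a,b\ra\ge4$. If equality holds, $\la a,v\ra$ is even.
\end{lem}

\begin{proof}
Write $a=\alpha v-\beta w$, and put $\alpha'=\min(\alpha,1-\alpha)$,
$\beta'=\min(\beta,1-\beta)$. Modulo $\Z v+\Z w$, the class $a$ is congruent to
some $a_0=\pm\alpha'v\pm\beta'w$.
So $p=\alpha'v^2$ and $p'=\beta'w^2$ are positive integers,
$p\equiv\la a,v\ra$ modulo $2$, and:
\begin{equation} \label{ab}
\la a,b\ra=\alpha(1-\alpha)v^2+\beta(1-\beta)w^2=p+p'-a_0^2.
\end{equation}
If one of $\alpha'$, $\beta'$ were $1/2$, so would be the other, because $v$ and
$w$ are primitive. We would then have $a=b$.
Hence $v^2\ge2p+2$ and $w^2\ge2p'+2$, so that:
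\[
2a_0^2=\frac{2p^2}{v^2}+\frac{2p'^2}{w^2}\le p+p'-2+\frac1{p+1}+\frac1{p'+1}.
\]
As $a_0^2\ge2$, we get $p+p'\ge5$. Then the last two terms add up to less than
$1$, so $p+p'\ge2a_0^2+2$ and $\la a,b\ra\ge a_0^2+2\ge4$.

In case of equality, $p+p'=6$ and $p^2/v^2+p'^2/w^2=2$. Suppose that $p$ is
odd. If $p=p'=3$, the smaller of $v^2$, $w^2$ must be $8$, and the other $72/7$.
If $(p,p')=(1,5)$, then $v^2\ge4$ forces $w^2=14$, and $v^2=14/3$.
The case $(5,1)$ is symmetric. All of these are absurd.
\end{proof}

Given a flat family $G$ of sheaves on $S$ over a smooth variety $T$, let
$\tau_G$ be the $2$-form on $T$ obtained by pulling back the trace form of
$\Ext^1(G,G)$ through the Kodaira--Spencer map. It is a component of the trace
of the square of the Atiyah class, so it is additive on short exact sequences
of flat families, see \cite[Chapter 10]{HL}.
We use the same letter for a family and for its member at a given point.

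\begin{lem} \label{isotropic}
Let $0\to A\to E\to Q\to0$ be an exact sequence of flat families over $T$, where
$E$ induces a smooth morphism $T\to M$ and $A$ has interior class $a$.
Assume that $A$ and $Q$ have filtrations whose quotients $G_i$ are flat
families of stable factors. At a point of $T$, let $T_0$ be the tangent space
to the fibre of $T\to M$. Then the image of $T_0$ in
$W=\bigoplus_i\Ext^1(G_i,G_i)$ has dimension at most $1-\la a,v-a\ra$.
\end{lem}

\begin{proof}
By Lemma \ref{subsheaves}, the classes $x_1,\ldots,x_k$ of the stable factors of
$A$ lie in $P$. They have $\alpha_i>0$ and $\beta_i\le0$, so their mutual
products are positive integers. Therefore $\sum(x_i^2+2)\le a^2+2$.
The same holds for $Q$, whose factors have $\beta_i\geq 0$, and we get:
\[
\dim(W)\le a^2+(v-a)^2+4=v^2+4-2\la a,v-a\ra.
\]
Let $I_0\subset I$ be the images in $W$ of $T_0$ and of the whole tangent space.
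The symplectic form of $W$ pulls back to $\tau_E$, which has rank $v^2+2$ and
kernel $T_0$. So $I_0\subset I^\perp$ and $\dim(I)=\dim(I_0)+v^2+2$.
Hence $2\dim(I_0)\le\dim(W)-v^2-2$, as required.
\end{proof}

\begin{lem} \label{codim}
Every irreducible component of $Z$ that dominates $M$ has codimension at least
$5$ in $M\times M'$.
\end{lem}

\begin{proof}
Let $Z_0$ be such a component and $c$ its codimension. A sheaf which is not
simple has an endomorphism $\epsilon\ne0,1$ with $\epsilon^2=\epsilon$ or
$\epsilon^2=0$. We choose $f$ and $\epsilon$ over the geometric generic point of
$Z_0$ and spread them out. This gives a smooth variety $T$, \'etale over an open
subset of $Z_0$ and smooth over $M$, with exact sequences of flat families:
\[
0\to G\to E\to F\to0,\qquad 0\to A\to G\to A'\to0,
\]
where $A=\ker(\epsilon)$ and $A'=\im(\epsilon)$. Both are subsheaves of $E$, of
interior classes $a$ and $b=u-a$. We may choose $T$ so that Lemma
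\ref{isotropic} applies to each of them.

On $T_0$ we have $\tau_E=0$, so $\tau_F=-\tau_A-\tau_{A'}$.
The space $T_0$ has codimension $c$ in the symplectic space $\Ext^1(F,F)$, of
dimension $2g$. By Lemma \ref{isotropic}:
\begin{align*}
2g-2c&\le\rk(\tau_A|_{T_0})+\rk(\tau_{A'}|_{T_0})\\
&\le(1-\la a,v-a\ra)+(1-\la b,v-b\ra)=2g-2\la a,b\ra.
\end{align*}
Thus $c\ge\la a,b\ra$. If $\la a,v\ra$ is even, so is $\la b,v\ra$. Then the two
terms in parentheses are odd while the two ranks are even, and we get
$c\ge\la a,b\ra+1$. By Lemma \ref{lattice}, this settles the case $a\ne b$.

If $a=b$, then $\la a,b\ra=a^2=(v^2+w^2)/4$ is even, and is not $2$ by
\eqref{notfano}. So we are left with $a=b$, $a^2=4$ and $v^2+w^2=16$.

Suppose first that $\epsilon^2=0$. Then $A'\subset A$, and the two sheaves have
the same class, so $A'=A$. Hence $\tau_E-\tau_F=2\tau_A$ has rank at most
$a^2+2=6$ on $T$, by the first inequality in the proof of Lemma
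\ref{isotropic}. But this form is the restriction of a symplectic form on
$M\times M'$, which has dimension $20$. So $20-2c\le6$.

Suppose now that $\epsilon^2=\epsilon$, so $G=A\oplus A'$. By the first equality
in \eqref{ab}, an interior class other than $a$ would violate Lemma
\ref{lattice}. So $t=2$, and all ranks in $P$ are multiples of $r/2$.
By Lemma \ref{subsheaves}, a subsheaf of $E$ of class $a$ is then stable, with
stable quotient. Any non-zero map $A\to E$ is injective, for otherwise Lemma
\ref{classes} would put the classes of its kernel and image in $P$, although
their ranks are positive and less than $r/2$.
So Lemma \ref{finite} applies to $\p(\Hom(A,E))$, and likewise to
$\p(\Hom(A',E))$.

It follows that, for fixed $E$, the isomorphism classes of $A$, $E/A$, $A'$ and
$E/A'$ determine $F=E/(A\oplus A')$ up to finitely many choices.
By Lemma \ref{isotropic}, the map recording these four classes has rank at most
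$2g-2a^2=2g-8$ on a fibre of $T\to M$. This fibre has dimension $2g-c$, so
$c\ge8$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{regular}]
The variety $M$ has trivial canonical bundle, so a very general $E$ lies on no
rational curve. By Lemma \ref{codim}, the fibre $Z_E\subset M'$ has codimension
at least $5$.

Let $Y_E$ be the scheme of pairs $(F,[f])$ with $F\in M'\setminus Z_E$ and
$0\ne f\in\Hom(E,F)$. \'Etale locally on $M'$, it is cut out in a projective
bundle by a square matrix computing $\Ext^\bullet(E,F)$, as in \S\ref{theta}.
Its equations are transverse at $(F,[f])$ exactly when
$\Ext^1(F,F)\to\Ext^1(E,F)$ is surjective. So $Y_E$ is smooth of dimension
$2g-1$ by Lemma \ref{injective}.

For general $C\in\bB$, the set $Z_E\cap J$ has codimension at least $5$ in $J$.
By generic smoothness, the fibre of $Y_E$ over $C$ is smooth of dimension $g-1$.
This fibre is the part of $Y_V$ lying over $J\setminus Z_E$, so $V$ is regular.
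\end{proof}

\begin{eg}
If the divisibility is $1$, there are no interior classes and $Z$ is empty.
For double EPW cubes we have $(v^2,w^2,t)=(4,4,2)$, and $a=u/2$ is an interior
class with $a^2=2$. The estimate in Lemma \ref{codim} then gives only $c\geq 3$.
\end{eg}

\section{Fibres of the map \texorpdfstring{$\varphi_H$}{phi}} \label{fibres}

We now show that a regular bundle is determined by its theta divisor, and that
a bundle of $M$ is determined by its restriction to a curve of $\bB$.

\subsection{Uniqueness of the bundle with a given theta divisor}

We keep the notation of \S\ref{theta}, with $g\ge4$.
In \cite[\S 4]{FF}, the cokernel of a matrix of forms is recovered from its
degeneracy locus by applying the Lefschetz theorem to a complete intersection in
a projective bundle. The next lemma uses the same technique on $J$.

\begin{lem} \label{classgroup}
Let $V$ be regular. Then $\Theta_V$ is a normal integral divisor, and $\sL_V$
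is a reflexive sheaf of rank $1$ on it. The cokernel of
$\Pic(J)\to\cl(\Theta_V)$ is generated by $\sL_V$, and is isomorphic to $\Z$ or
to $\Z/2$.
\end{lem}

\begin{proof}
Let $Z'\subset J$ be the closed set in the definition of regularity.
By Hopf's lemma, the values of a pairing without zero divisors between two
spaces of dimension $h\geq 1$ span at least $2h-1$ dimensions.
So, away from $Z'$, the locus where $\hh^0(V\otimes\xi)=h$ has codimension at
least $2h-1$, and $\Theta_V$ is smooth where $h=1$.
Hence $\Theta_V$ is a divisor which is smooth in codimension $1$, and so it is
normal. Its class $r\vartheta$ is ample, so it is connected, hence integral.
The sheaf $\sL_V$ has projective dimension $1$ on $J$. So it is Cohen--Macaulay,
and thus reflexive, of rank $1$ on $\Theta_V$.

Let $T\subset J$ be the intersection of $g-4$ general very ample divisors, with
$T=J$ if $g=4$. Put $\Theta_T=\Theta_V\cap T$ and $Y_T=Y_V\cap\pi^{-1}(T)$.
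We have $\Pic(J)\cong\Pic(T)$. We also have $\cl(\Theta_V)\cong\cl(\Theta_T)$,
because by \cite[Theorem 1]{RS} the class group of a normal projective variety
of dimension at least $4$ restricts isomorphically to that of a general
hyperplane section.

The fourfold $T$ avoids $Z'$ and the locus $h\ge3$, and meets the locus $h=2$ in
dimension at most $1$. By Bertini's theorem $Y_T$ is a smooth threefold.
It is the zero scheme of a section of an ample bundle on $\p(\sA|_T)$, of the
expected dimension. By Sommese's Lefschetz theorem \cite[\S 7.1]{La04}, $Y_T$ is
connected and:
\[
\Pic(Y_T)=\Pic(T)\oplus\Z\cdot\OO(1).
\]
The map $Y_T\to\Theta_T$ is an isomorphism where $h=1$, and its other fibres
are lines. So $\cl(\Theta_T)$ is the quotient of $\Pic(Y_T)$ by the classes of
the exceptional divisors, if there are any. Such a divisor is a $\p^1$-bundle
over a curve. By adjunction the canonical bundle of $Y_T$ is pulled back from
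$T$, so this divisor has degree $-2$ on its fibres. Its class is therefore
$\OO(-2)$ modulo $\Pic(T)$.

So the cokernel in the statement is $\Z$ or $\Z/2$, generated by $\OO(1)$.
Finally, where $h=1$ we have $\sL_V\cong\OO(-1)\otimes\det(\sB)\otimes\det(\sA)^*$.
\end{proof}

For bundles of rank $1$, the Fourier--Mukai argument below is found in
\cite{BP}.

\begin{lem} \label{unique}
Assume that $C$ is not hyperelliptic. Let $V$, $V'$ be regular bundles of the
same rank and slope. If $\Theta_V=\Theta_{V'}$ as sets, then $V\cong V'$.
\end{lem}

\begin{proof}
Both divisors are reduced, so they are equal. By Lemma \ref{classgroup},
$\sL_{V'}$ has the class of $\sL_V$, or the opposite class, modulo $\Pic(J)$.
The opposite class is represented by:
\[
\sL_V^\dagger=\cok(\psi^*)=\EExt^1_J(\sL_V,\OO_J)\cong
\HHom(\sL_V,\OO_{\Theta_V}(\Theta_V)).
\]
These sheaves are reflexive, so there is $\sN\in\Pic(J)$ with:
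\[
\sL_{V'}\cong\sL_V\otimes\sN,\qquad\mbox{or}\qquad
\sL_{V'}\cong\sL_V^\dagger\otimes\sN.
\]
Each of $\sL_V$, $\sL_V^\dagger$, $\sL_{V'}$ has Chern character $r\vartheta$ on
$J$. Hence $\vartheta\cdot c_1(\sN)=0$ in $\HH^4(J,\Q)$. By the hard Lefschetz
theorem, $\sN$ lies in $\hat J=\Pic^0(J)$.

Choose an origin $\xi_0\in J$, and let $\Phi:D^b(\hat J)\to D^b(J)$ be Mukai's
equivalence \cite{Mu81}. Let $j:C\to\hat J$ be the Abel--Jacobi embedding
$x\mapsto\sP|_{\{x\}\times J}$. By the definition of $\psi$ and by relative
duality:
\[
\sL_V\cong\Phi(j_*(V\otimes\xi_0))[1],\qquad
\sL_V^\dagger\cong\Phi((-j)_*(\omega_C\otimes V^*\otimes\xi_0^*))[1].
\]
Under $\Phi$, tensoring with $\sN$ corresponds to a translation of $\hat J$.
Comparing supports, we see that a map $z\mapsto\pm z+z_0$ preserves $j(C)$,
with the minus sign in the second case. It induces an automorphism of $C$ acting
on $\HH^0(\omega_C)$ by the same sign. This automorphism is the identity, since
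the canonical map of $C$ is an embedding. So we are in the first case and
$z_0=0$. Hence $j_*(V\otimes\xi_0)\cong j_*(V'\otimes\xi_0)$.
\end{proof}

\subsection{From the curve to the surface}

Let $S$ be adapted. The proof of the following lemma is a variant of
Bogomolov's argument for restriction theorems, cf.\ \cite[\S 7.3]{HL}.

\begin{lem} \label{restriction}
Let $E,E'\in M$ and $C\in\bB$. If $E|_C\cong E'|_C$, then $E\cong E'$.
\end{lem}

\begin{proof}
It is enough to prove that $\Ext^1(E,E'(-C))=0$. Indeed the isomorphism then
lifts to a non-zero map $E\to E'$, which is invertible by stability.
So suppose that there is a non-split extension:
\[
0\to E'(-C)\to G\to E\to0.
\]
The class of $G$ is $2v-rw+rde$. Let
$x_i=\alpha_iv+\beta_iw+\kappa_ie+\eta_i$ be the classes of its stable factors
$G_i$, and $r_i$ their ranks, with $G_1\subset G$ of maximal slope.
Their slopes lie between those of $E'(-C)$ and $E$, so $-r_i\le\beta_i\le0$.
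Also $|\beta_1|\le r_1/2$.
If $\beta_1$ were zero, the locally free stable sheaf $G_1$ would map
isomorphically onto $E$ and split the sequence. So $\beta_1\ne0$.

Since $\alpha_i\le2$ and $x_i^2\ge-2$, \eqref{square} gives
$\kappa_i\le d\beta_i^2/r_i+(m_0+\eta_i^2)/2r_i$.
Summing, and using $\sum\kappa_i=rd=d\sum|\beta_i|$, we obtain:
\[
d\sum_i|\beta_i|\left(1-\frac{|\beta_i|}{r_i}\right)\le\sum_i\frac{m_0+\eta_i^2}{2r_i}.
\]
The terms on the left are non-negative. There are at most $2r$ factors, of rank
at most $2r$, so all $\eta_i$ vanish by c) of Definition \ref{adapted}.
Then $r_i\ge\rho$ and there are at most $2t$ factors, so the right-hand side is
at most $tm_0/\rho<1/t$. But $t\beta_1$ is now a non-zero integer, so the
left-hand side is at least $d/2t>1/t$. This is a contradiction.
\end{proof}

\subsection{Proof of the main result}

The set of pairs $(X,H)\in\sM$ for which $\varphi_H$ is birational onto its
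image is constructible. So it suffices to show that it is Zariski dense.
By Lemma \ref{dense}, we only have to treat the pairs $(X_v,H_v)$ coming from an
adapted surface.

Let $M^\circ\subset M$ be the complement of countably many proper closed
subsets on which Proposition \ref{regular} holds. In the Kummer case we choose
the Albanese fibre $X_v$ so that it meets $M^\circ$.
If $E\in X_v\cap M^\circ$, then $\Hom(E,F)=0$ for some $F\in M'$, by Lemma
\ref{classgroup}. In view of \eqref{sections}, $E$ is not a base point of
$|H_v|$.

Let $E,E'\in X_v\cap M^\circ$ have the same image under $\varphi_{H_v}$. The
same sections of $H_v$ vanish at $E$ and at $E'$, so for all $F\in M'$:
\[
\Hom(E,F)\ne0\quad\Longleftrightarrow\quad\Hom(E',F)\ne0.
\]
Choose $C\in\bB$ not hyperelliptic, such that $E^*|_C$ and $E'^*|_C$ are both
regular. These two bundles have the same theta divisor, so they are isomorphic
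by Lemma \ref{unique}. Then $E\cong E'$ by Lemma \ref{restriction}.
Thus $\varphi_{H_v}$ is injective outside countably many proper closed subsets
of $X_v$. It is therefore birational onto its image, and the theorem is proved.

\medskip

For the corollary, recall from \cite{BLMNPS,PPZ} that the algebraic Mukai
lattice of the Kuznetsov component is $A_2$ for a very general cubic fourfold,
and $A_1\oplus A_1$ for a very general Gushel--Mukai fourfold.
The moduli space with Mukai vector $v$ is of $\Kn$ type and has dimension
$v^2+2$. It is a very general member of a locally complete polarized family,
and its Picard group is generated by a primitive vector $w$ of that lattice
orthogonal to $v$. By assumption $v^2\ge8$.
In $A_1\oplus A_1$ we have $w^2=v^2$. The lattice $A_2$ does not represent $4$,
and in it $w^2=2$ forces $v^2=6$. So $w^2\ge6$ in both cases, and the theorem
applies. \qed

\end{document}
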